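\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\FZ}{\mathrm{FZ}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\mean}[1]{\langle\!\langle #1\rangle\!\rangle}

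\begin{document}
\title{\bfseries Symplectic invariants of the mapping class groups\\ and the Faber--Zagier relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute, in every genus, the algebra of symplectic invariants that Morita proposed as a model for the tautological ring of the mapping class group of a closed surface. It is the polynomial algebra on the Mumford--Morita--Miller classes modulo exactly the Faber--Zagier relations. In particular, all these relations follow from the contraction formula for twisted classes and the vanishing of one Pfaffian, which gives an elementary proof of them in cohomology. Morita conjectured that his algebra satisfies Poincar\'e duality and is isomorphic to the tautological ring. We disprove the first assertion in all sufficiently large genera, and show that the second is equivalent to the completeness of the Faber--Zagier relations in cohomology.
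\end{abstract}

\section*{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq2$ and let $\Gamma_g$ be its mapping class group. The Mumford--Morita--Miller classes $e_i\in H^{2i}(\Gamma_g;\bQ)$ generate the \emph{tautological ring} $\mathcal{R}_g\subset H^*(\Gamma_g;\bQ)$, which is therefore a quotient of $P=\bQ[e_1,e_2,\dots]$. There is no relation in the stable range. Beyond it there are two classical sources of relations: the geometry of algebraic curves, which leads to the Faber--Zagier relations, and the invariant theory of the symplectic group, which leads to a conjecture of Morita. We prove that these two sources give the same ideal, and we draw the consequences for that conjecture; see Theorems~\ref{A} and~\ref{C}.

\paragraph*{Background on the Faber--Zagier relations.}
Put $\kappa_i=(-1)^{i+1}e_i$ and $\kappa_0=2g-2$. Consider the series
\[
A(t)=\sum_{i\geq0}\frac{(6i)!}{(3i)!\,(2i)!}\,t^i,\qquad
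B(t)=\sum_{i\geq0}\frac{(6i)!}{(3i)!\,(2i)!}\,\frac{6i+1}{6i-1}\,t^i,
\]
and $\Psi=f_0A+f_1B$, where $f_0=1+\sum_{k\geq1}p_{3k}t^k$ and $f_1=\sum_{k\geq0}p_{3k+1}t^k$ depend on formal variables $p_k$. Write $\log\Psi=\sum_r \psi_rt^r$. For a partition $\sigma$ with no part congruent to $2$ modulo $3$, let $\FZ(r,\sigma)\in P$ be the coefficient of $t^r\prod_ip_{\sigma_i}$ in $\exp(-\sum_r\psi_r\kappa_rt^r)$. The \emph{Faber--Zagier relations} are the elements $\FZ(r,\sigma)$ such that
\begin{equation*}
3r-g-1-|\sigma|\ \text{ is even and non-negative}.\tag{$*$}
\end{equation*}
We denote their linear span by $\FZ_g\subset P$.

Pandharipande and Pixton \cite{PP} proved that these relations hold in the Chow ring of the moduli space of curves, by virtual localisation on spaces of stable quotients. A proof in cohomology through Witten's $3$-spin class is due to Pandharipande, Pixton and Zvonkine \cite{PPZ}. The relations are expected to be complete \cite{Pix}. Faber's computer calculations, reported in \cite{PP,Pan}, show that $P/\FZ_g$ is a Poincar\'e duality algebra with socle in cohomological degree $2g-4$ for $g\leq23$, but not for $g=24$.

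\paragraph*{Morita's algebra.}
Let $H=H^1(\Sigma_g;\bQ)$, let $\omega\in\Lambda^2H$ be the symplectic class, and put $\Sp=\Sp(H)$ and $U=\Lambda^3H/\omega\wedge H$. For $g\geq3$, the self-dual representation $U$ is the rational abelianisation of the Torelli group, and $\Lambda^2U$ contains a unique copy of the irreducible representation $[2^2]$; see \cite{Hain,Mor06}. For $g=2$ we have $U=0$. Set
\[
\fB_g=\Lambda^*U/([2^2]),\qquad \fA_g=(\fB_g)^{\Sp}.
\]
The extended Johnson homomorphism induces a map of graded algebras $\fA_g\to H^*(\Gamma_g;\bQ)$, whose image is $\mathcal{R}_g$ by a theorem of Kawazumi and Morita \cite{KM96,KM01}. For closed surfaces, Morita's conjecture \cite[Conj.~1]{Mor06} makes two assertions:
\begin{itemize}
\item[(M1)] the map $\fA_g\to\mathcal{R}_g$ is an isomorphism;
\item[(M2)] $\fA_g$ is a Poincar\'e duality algebra of dimension $2g-4$.
\end{itemize}

The algebra $\fA_g$ is polynomial in a stable range \cite{GN,KM01}. Morita \cite{Mor03} used its first unstable relations to show that $e_1,\dots,e_{\lfloor g/3\rfloor}$ generate $\mathcal{R}_g$. Petersen, Tavakol and Yin \cite{PTY} determined the tautological classes with symplectic coefficients for $g\leq4$. Randal-Williams \cite{RW} and Yin \cite{Yin} extracted many relations from the closely related vanishing of the $(g+1)$st power of the theta class on the universal Jacobian, and recovered the known relations in low genus by computer. Clader and Janda \cite{CJ} showed that this vanishing follows from the $3$-spin relations. Together with \cite{Pix}, their result indicates that invariant theory gives \emph{nothing more} than $\FZ_g$. We are not aware of an earlier proof that it gives \emph{all} of $\FZ_g$, nor of an earlier determination of $\fA_g$ for general $g$.

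\paragraph*{Results.}
Our main result determines Morita's algebra.

\begin{athm}[Theorems~\ref{thm:invariants} and~\ref{thm:comparison}]\label{A}
For every $g\geq2$, there is an isomorphism of graded algebras $\fA_g\cong P/\FZ_g$.
\end{athm}

The proof shows that the Faber--Zagier relations are identities of linear algebra. The classes $e_i$ make sense for any deformation of the Frobenius algebra $H^*(\Sigma_g;\bQ)$, in the sense of Definition~\ref{def:deformation}.

\begin{athm}[Theorem~\ref{thm:universal}]\label{B}
An element of $P$ vanishes for every Frobenius deformation of $H^*(\Sigma_g;\bQ)$ if and only if it lies in $\FZ_g$.
\end{athm}

The universal surface bundle provides such a deformation. We thus obtain a proof of the Faber--Zagier relations in $H^*(\Gamma_g;\bQ)$ that uses no algebraic geometry. Finally, we deduce that Morita's conjecture is false.

\begin{athm}[Theorem~\ref{thm:conjecture}]\label{C}
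Assertion \textup{(M2)} fails for all sufficiently large $g$. For each $g$, assertion \textup{(M1)} holds if and only if $\FZ_g$ is the kernel of $P\to\mathcal{R}_g$. Given Faber's calculations, both assertions hold for $g\leq23$, and \textup{(M2)} fails for $g=24$.
\end{athm}

We share the use of the contraction formula with Kawazumi and Souli\'e \cite{KS}. To compute stable cohomology with coefficients in the homology of the unit tangent bundle, they identify a connecting homomorphism with the contraction by the Earle class $m_{1,1}$. The contraction formula of \cite{KM01} turns this map into a Koszul differential, so that the problem becomes one of commutative algebra.

We apply the contraction formula outside the stable range, and to all the twisted Mumford--Morita--Miller classes $m_{i,j}$ of \cite{Kaw} at once. Contraction by a class with one leg is a derivation of the polynomial algebra on the $m_{i,j}$. Morita's relations are complete contractions of elements killed by the derivations attached to $m_{0,1}$ and $m_{1,1}$, whereas the Faber--Zagier relations are complete contractions of elements subject to no such constraint. Splitting off the two extra variables expresses the latter in terms of the former, and both parts of condition $(*)$ appear in a single product of integers; see Proposition~\ref{prop:formula}. The description of $A$ and $B$ by Airy integrals, which we also use, is well known \cite{BJP}.

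\paragraph*{Perspectives.}
We do not decide (M1) for $g\geq24$. By Theorem~\ref{C}, it is the open problem of the completeness of the Faber--Zagier relations in cohomology. Morita's conjecture also has a version for surfaces with a marked point, which we do not treat.

\paragraph*{Outline.}
In \S\ref{s1}, we recall the contraction formula and present $\fA_g$ as the quotient of $P$ by an ideal $I_g$ of Pfaffian relations. In \S\ref{s2}, we set up the calculus of contractions. In \S\ref{s3}, we prove that $I_g=\FZ_g$ and deduce the theorems.

\paragraph*{Conventions and notations.}
We work over $\bQ$ and put $\chi=2-2g$, $e_0=\chi$ and $e_{-1}=0$. From now on, \emph{degree} means half of the cohomological degree, so $e_i$ has degree $i$.

We regard $H$ as an odd super vector space and use the Koszul sign rule. Thus the intersection form is symmetric, the trace of $\mathrm{id}_H$ is $N=-2g$, and a symmetric tensor on $H$ is alternating in the usual sense. Multilinear identities are written for even elements, after an extension of scalars if needed; this determines all signs.

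\section{Frobenius algebras and symplectic invariants}\label{s1}

We first recall the twisted classes in the language of Frobenius algebras (\S\ref{ss:contraction}), and then identify the moduli problem represented by Morita's algebra (\S\ref{ss:morita}). Similar graphical descriptions of the twisted classes appear in \cite{KM01,KRW,PTY}.

\subsection{The contraction formula}\label{ss:contraction}

Write $V=H^*(\Sigma_g;\bQ)=\bQ1\oplus H\oplus\bQ\varpi$, with its Poincar\'e pairing normalised by $\langle1,\varpi\rangle=1$. Let $R$ be a supercommutative algebra. Suppose that $R\otimes V$ is given the structure of a supercommutative $R$-algebra, with unit $1$, such that $\langle ab,c\rangle=\langle a,bc\rangle$. Put $\int a=\langle a,1\rangle$. Let $\Delta\in V\otimes V$ be the tensor dual to the pairing, and let $e$ be the product of its two factors. Then $\int1=0$ and $\int e=\chi$.

\begin{defn}\label{def:deformation}
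Such a structure is a \emph{Frobenius deformation} over $R$ if $\int ea=0$ for all $a\in H$. It defines an algebra map $P\to R$ by $e_i\mapsto\int e^{i+1}$.
\end{defn}

The element
\begin{equation}\label{eq:w}
w=\frac{e}{\chi}-\frac{e_1}{2\chi^2}
\qquad\text{satisfies}\qquad \int w=1,\quad \int w^2=0.
\end{equation}
In a Frobenius deformation $e$ lies in $R\oplus R\varpi$, and therefore $w=\varpi$.

\begin{eg}\label{eg:bundle}
Let $E\to B\Gamma_g$ be the universal surface bundle, with vertical Euler class $e^{\mathrm{top}}$. Let $\mathcal{O}$ be the coordinate ring of $\Sp$, on which $\Gamma_g$ acts by translation, and put $R=H^*(\Gamma_g;\mathcal{O})$. The local system $H\otimes\mathcal{O}$ has an $\mathcal{O}$-basis of invariant sections, and these sections span a copy of $H$.

Since $\chi\neq0$, the map $a\mapsto\chi^{-1}\int e^{\mathrm{top}}a$ splits $R\to H^*(E;\mathcal{O})$. Hence each of these sections lifts to $H^1(E;\mathcal{O})$, uniquely if we require $\int e^{\mathrm{top}}a=0$. The Leray--Hirsch theorem gives an isometry $H^*(E;\mathcal{O})\cong R\otimes V$, where $\varpi$ is defined by formula \eqref{eq:w} applied to $e^{\mathrm{top}}$.

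The tensor $\Delta$ is the class of the fibrewise diagonal, so $e=e^{\mathrm{top}}$. We obtain a Frobenius deformation whose classes $e_i$ are the usual ones in the direct summand $H^*(\Gamma_g;\bQ)$ of $R$. The forms $\int e^ia_1\cdots a_j$ on $H$ are the twisted Mumford--Morita--Miller classes.
\end{eg}

Let $\sC$ be the $P$-linearisation of the category of oriented $2$-dimensional cobordisms, in which a closed component of genus $i$ is replaced by the scalar $e_{i-1}$. We add direct sums and images of idempotents. The circle $\sF$ is a commutative Frobenius algebra in $\sC$, and a Frobenius deformation over $R$ defines a symmetric monoidal functor from $\sC$ to $R$-supermodules with $\sF\mapsto R\otimes V$; see \cite{Kock}. We keep the symbols $\int,\Delta,e,w$ for the corresponding morphisms of $\sC$.

Let $m_{i,j}\colon\sF^{\otimes j}\to\one$ be the connected surface of genus $i$ with $j$ boundary circles, or \emph{legs}. It represents the form $\int e^ia_1\cdots a_j$. The $P$-module $\Hom(\sF^{\otimes n},\one)$ is free on the partitions of $\{1,\dots,n\}$ into non-empty blocks, each labelled by a genus. Gluing surfaces gives the \emph{contraction formula}: inserting $\Delta$ in two legs has the effect
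\begin{equation}\label{eq:contraction}
m_{i,j}\otimes m_{i',j'}\longmapsto m_{i+i',\,j+j'-2},\qquad
m_{i,j}\longmapsto m_{i+1,\,j-2},
\end{equation}
according as the legs lie on different components or on the same one.

By \eqref{eq:w}, the endomorphism $\pi(a)=a-\int wa-w\int a$ of $\sF$ is an orthogonal projection. Its image $\sH$ has dimension $\chi-2=-2g$, and $\sF=\one\oplus\sH\oplus\one$. In a Frobenius deformation, $\sH$ is sent to $R\otimes H$. Contracting along $\sH$ amounts to replacing $\Delta$ by $\Delta-1\otimes w-w\otimes1$, which produces correction terms as in \cite{KM01}.

\begin{defn}
Let $W_n\colon\one\to\sF^{\otimes n}$ be the sum, over the perfect matchings of $\{1,\dots,n\}$, of the corresponding products of copies of $\Delta$. The \emph{Pfaffian} is $\cK=\pi^{\otimes(2g+2)}\circ W_{2g+2}$. We define the homogeneous ideal
\[
I_g=\{\alpha\circ\cK\;:\;\alpha\in\Hom(\sF^{\otimes(2g+2)},\one)\}\subset P.
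\]
\end{defn}

\begin{lem}\label{lem:vanishing}
For every Frobenius deformation over $R$, the map $P\to R$ kills $I_g$.
\end{lem}

\begin{proof}
The image of $\cK$ is a symmetric tensor in $R\otimes H^{\otimes(2g+2)}$. It is zero because $H$ is odd of dimension $2g$.
\end{proof}

\subsection{Morita's algebra}\label{ss:morita}

\begin{prop}\label{prop:represent}
Sending a Frobenius deformation over $R$ to the form $\gamma(a,b,c)=\int abc$ on $H$ defines a bijection between Frobenius deformations over $R$ and superalgebra maps $\fB_g\to R$.
\end{prop}

\begin{proof}
A commutative unital product for which the pairing is invariant is the same as a choice of symmetric forms
\[
\gamma(a,b,c)=\langle ab,c\rangle,\quad q(a,b)=\langle ab,\varpi\rangle,\quad l(a)=\langle a\varpi,\varpi\rangle,\quad s=\langle\varpi^2,\varpi\rangle
\]
on $H$. Let $a\circ b$, $q^\sharp a$ and $l^\sharp$ be the elements of $R\otimes H$ dual to $\gamma(a,b,-)$, $q(a,-)$ and $l$. Then
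\[
ab=q(a,b)+a\circ b+\langle a,b\rangle\varpi,\qquad a\varpi=l(a)+q^\sharp a,\qquad \varpi^2=s+l^\sharp .
\]
The quantity $\int ea$ is the trace of $\gamma(a,-,-)$. Its vanishing thus says that $\gamma$ factors through $U$, in other words that it defines an algebra map $\Lambda^*U\to R$. It remains to study associativity.

Let $L_a$ be multiplication by $a$. The product is associative if and only if the tensor
\[
C(a,b,c,d)=\langle[L_a,L_b]c,d\rangle=\langle ad,bc\rangle-\langle ac,bd\rangle
\]
on $R\otimes V$ vanishes. This tensor has the symmetries of a Riemann curvature tensor and is zero when an argument equals $1$. It therefore has three components. For $a,b,c,d$ in $R\otimes H$, they are
\begin{align*}
C(a,b,c,d)&=C_\gamma(a,b,c,d)+q(a,d)\langle b,c\rangle+q(b,c)\langle a,d\rangle\\
&\qquad-q(a,c)\langle b,d\rangle-q(b,d)\langle a,c\rangle,\\
\rho(a,b,c):=C(a,b,c,\varpi)&=l(a)\langle b,c\rangle-l(b)\langle a,c\rangle+q(a,b\circ c)-q(b,a\circ c),\\
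\tau(a,b):=C(a,\varpi,b,\varpi)&=\langle q^\sharp a,q^\sharp b\rangle-s\langle a,b\rangle-l(a\circ b),
\end{align*}
where $C_\gamma(a,b,c,d)=\langle a\circ d,b\circ c\rangle-\langle a\circ c,b\circ d\rangle$.

The traces of these components, taken over $(b,c)$, $(b,c)$ and $(a,b)$ respectively, contain the terms $(N-2)q+\mathrm{tr}(q)\langle-,-\rangle$, $(N-1)l$ and $-Ns$. Since $N<0$, there is a unique choice of $q$, then of $l$, then of $s$, that makes all three traceless. With this choice, the first component is the traceless part of $C_\gamma$.

The traceless curvature tensors on the odd space $H$ form the representation $[2^2]$. The coefficients of the traceless part of $C_\gamma$ therefore span the image of an equivariant map $[2^2]\to\Lambda^2U$. This map is non-zero for $g\geq3$. Indeed, in a symplectic basis $(a_i,b_i)$, its value on a highest weight vector is a non-zero multiple of $\sum_{i\geq3}\gamma(a_1,a_2,a_i)\,\gamma(a_1,a_2,b_i)$, and the factors in this sum are linearly independent in $U$. Hence the first component vanishes if and only if $\Lambda^*U\to R$ factors through $\fB_g$. This is also true, trivially, for $g=2$.

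Assume that the first component vanishes. We show that the other two do as well. The Jacobi identity for the operators $L_a$ reads
\begin{equation}\label{eq:jacobi}
\sum_{\text{cyclic in }a,b,c}\big(C(b,c,d,af)+C(b,c,f,ad)\big)=0 .
\end{equation}
For five arguments in $R\otimes H$, it becomes
\[
\sum_{\text{cyclic in }a,b,c}\big(\langle a,f\rangle\rho(b,c,d)+\langle a,d\rangle\rho(b,c,f)\big)=0.
\]
Taking the trace over $(a,f)$ gives $(N-1)\rho=0$, so $\rho=0$. Now \eqref{eq:jacobi} with $c=\varpi$ becomes
\[
\langle a,f\rangle\tau(b,d)+\langle a,d\rangle\tau(b,f)-\langle b,f\rangle\tau(a,d)-\langle b,d\rangle\tau(a,f)=0 .
\]
Its trace over $(a,f)$ is $N\tau=0$, so $\tau=0$.
\end{proof}

The identity of $\fB_g$ corresponds to a universal deformation. In it, the forms $q,l,s$ are equivariant polynomials in $\gamma$, homogeneous of degrees $2,3,4$. The resulting map $P\to\fB_g$ is therefore graded and lands in $\fA_g$.

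\begin{thm}\label{thm:invariants}
This map induces an isomorphism $P/I_g\cong\fA_g$.
\end{thm}

\begin{proof}
The map kills $I_g$ by Lemma~\ref{lem:vanishing}. We use the fundamental theorems of invariant theory for $\Sp$, in the following form \cite{Weyl,LZ}. The invariants of $H^{\otimes n}$ are spanned by the perfect matchings. The relations among matchings are spanned by the sums obtained by fixing a matching outside a set of $2g+2$ points and letting it vary over all matchings of this set.

By reductivity and the first theorem, $\fA_g$ is spanned by complete contractions of copies of $\gamma=m_{0,3}$ along $H$. Each of these is the image of an element of $\mathrm{End}_{\sC}(\one)=P$. This proves surjectivity.

For injectivity, we construct a deformation over an algebra containing $P/I_g$, in the manner of Procesi's embedding theorem \cite{Pro}. Let $\overline{\sC}$ be the idempotent completion of the quotient of $\sC$ by the tensor ideal generated by $\cK$. The endomorphisms of $\one$ in this tensor ideal are the composites $\alpha\circ\cK$, so $\mathrm{End}_{\overline{\sC}}(\one)=P/I_g$.

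Let $\mathsf{Rep}$ be the category of finite-dimensional algebraic representations of $\Sp$, with parity given by the action of $-\mathrm{id}$. Each of its objects is a summand of a sum of tensor powers of $H$. In $\overline{\sC}$, the object $\sH$ is symmetrically self-dual of dimension $-2g$ and satisfies $\cK=0$. The two fundamental theorems thus give a symmetric monoidal functor $\Theta\colon\mathsf{Rep}\to\overline{\sC}$ with $\Theta H=\sH$. Put
\[
\Omega(X)=\bigoplus_{M\text{ irreducible}}M\otimes\Hom_{\overline{\sC}}(\Theta M,X),
\]
so that $\Hom_{\Sp}(M,\Omega X)=\Hom_{\overline{\sC}}(\Theta M,X)$ for every $M$ in $\mathsf{Rep}$. By this adjunction, $\Omega$ is lax symmetric monoidal. Hence $R=\Omega(\one)$ is a supercommutative algebra with $R^{\Sp}=P/I_g$. By duality, $\Omega(\Theta M)\cong R\otimes M$, compatibly with tensor products.

The decomposition $\sF=\one\oplus\sH\oplus\one$ is an isometry $\sF\cong\Theta V$. It follows that $\Omega(\sF)$ is a Frobenius deformation over $R$, whose map $P\to R$ has kernel $I_g$. By Proposition~\ref{prop:represent}, this map factors through $P\to\fB_g$. The kernel of the latter is therefore contained in $I_g$.
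\end{proof}

\section{Contraction calculus and tools}\label{s2}

We now turn the contraction formula into a calculus on a polynomial algebra. All identities in this section hold in that algebra or in $P$ itself, before any relation is imposed.

\subsection{Contractions as derivations}

Let $\cT$ be the polynomial $P$-algebra on symbols $[e^ix^j]$, for $i\geq0$ and $j\geq1$. Put $[e^i]=e_{i-1}$, and extend the bracket to a $\cT$-linear map $\cT[e,x]\to\cT$. We think of $[e^ix^j]$ as $m_{i,j}(x,\dots,x)$. The algebra $\cT$ is graded by the number of \emph{legs}, that is, of letters $x$. Its part with $n$ legs is the module of $\mathfrak{S}_n$-coinvariants of $\Hom(\sF^{\otimes n},\one)$, through $\alpha\mapsto\alpha(x,\dots,x)$. We also extend the \emph{degree} to $\cT[e,x]$: the letter $e$ has degree $1$, the letter $x$ has degree $\frac12$, and the bracket lowers degrees by $1$.

The \emph{mean} is the $P$-linear map
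\[
\bE\colon\cT\to P,\qquad \bE(\alpha(x,\dots,x))=\alpha\circ W_n .
\]
Thus the mean of a product of brackets is a sum over all perfect matchings of its legs. A matching defines a graph whose vertices are the brackets. By \eqref{eq:contraction}, a component of this graph with first Betti number $b$, carrying $i$ letters $e$ in total, contributes the factor $[e^{i+b}]$. The mean preserves degrees. We extend it to series that have finitely many terms in each degree.

For $h\in P[e,x]$, let $D_h$ be the $P$-linear derivation of $\cT$ defined by $D_h[f]=[hf']$ for $f\in P[e,x]$, where $f'=\partial f/\partial x$. For $h=e^i$, this is the contraction by $m_{i,1}$. In particular $D_e[e^ix]=e_i$, so that on elements with one leg $D_e$ is, up to sign, the Koszul differential of \cite{KS}.

\begin{lem}\label{lem:parts}
For $h\in P[e,x]$ and $F\in\cT$, we have $\bE([xh]F)=\bE\big([eh']F+D_hF\big)$.
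\end{lem}

\begin{proof}
The distinguished leg of $[xh]$ is matched either with a leg of $h$ or with a leg of $F$. Apply \eqref{eq:contraction} in each case.
\end{proof}

\subsection{Splitting off the classes $m_{0,1}$ and $m_{1,1}$}

With $w$ as in \eqref{eq:w}, put
\[
u=[wx],\qquad v=[x],\qquad \xi=\pi(x)=x-u-vw .
\]
The elements $u$ and $v$ span the same $P$-module as $m_{0,1}$ and $m_{1,1}$. Let $\cT_0\subset\cT$ be the $P$-subalgebra generated by the brackets $[e^i\xi^j]$. From $[1]=0$, $[w]=1$ and $[w^2]=0$, we obtain
\begin{equation}\label{eq:zero}
[\xi]=[w\xi]=0,\qquad D_1u=D_wv=1,\qquad D_1v=D_wu=0 .
\end{equation}
Extend $D_h$ to $\cT[e,x]$ by $x\mapsto h$ and $e\mapsto0$, so that it commutes with the bracket. Then $D_1\xi=D_w\xi=0$, and hence $D_1$ and $D_w$ vanish on $\cT_0$.

\begin{lem}\label{lem:split}
Let $G\in\cT_0$ have $n$ legs.
\begin{enumerate}
\item If $n>2g$, then $\bE(G)\in I_g$. The means $\bE(G)$ with $n=2g+2$ span $I_g$.
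\item For $a,b\geq0$, we have $\bE(Gu^av^b)=\delta_{a,b}\,a!\,\bE(G)$.
\item We have $\bE([\xi^2]G)=(n-2g)\,\bE(G)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $G=\alpha(\xi,\dots,\xi)$, so that $\bE(G)=\alpha\circ\pi^{\otimes n}\circ W_n$. This is zero for odd $n$, and is $\alpha\circ\cK$ for $n=2g+2$. For $n=2m>2g+2$, the tensor $\binom{m}{g+1}W_n$ is a sum of permuted copies of $W_{2g+2}\otimes W_{n-2g-2}$. This proves (1).

Lemma~\ref{lem:parts} gives $\bE(vF)=\bE(D_1F)$ and $\bE(uF)=\bE(D_wF)$. Statement (2) follows by induction from \eqref{eq:zero}.

Finally, $[x^2]=[\xi^2]+2uv$. Lemma~\ref{lem:parts} with $h=x$ gives $\bE([x^2]G)=(\chi+n)\bE(G)$, while $\bE(uvG)=\bE(G)$ by (2). This proves (3).
\end{proof}

\subsection{The cubic insertion}

Put $S=-[x^3]/6$, which has degree $\frac12$. For $F\in\cT$, we define
\[
\mean{F}=\bE(F\exp S),
\]
and we write $\mean{F}_r\in P$ for its component of degree $r$.

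Put $y=1+x$. The algebra $\cT$ is also the polynomial $\bQ$-algebra on the brackets $[e^iy^j]$ other than $[1]=0$ and $[e]=\chi$. This gives a third grading, the \emph{weight}: the letter $e$ has weight $3$, the letter $y$ has weight $1$, and the bracket lowers weights by $3$. Thus $e_i$ has weight $3i$ and $w$ has weight $3$. The elements
\[
z:=1+u=[wy],\qquad v=[y],\qquad \xi=y-z-vw
\]
have weights $1$, $-2$ and $1$. Since $[e^i\xi^j]$ has degree $i+j/2-1$ and weight $3i+j-3$, we have
\begin{equation}\label{eq:weight}
\wt(G)=3r-m\quad\text{for $G\in\cT_0$ of degree $r$ with $2m$ legs.}
\end{equation}

\begin{lem}\label{lem:reduction}
Let $F\in\cT$ and $h\in P[e,x]$. Then
\begin{equation}\label{eq:square}
\mean{[hy^2]F}=\mean{[h]F+2[eh']F+2D_hF}.
\end{equation}
If $F$ is homogeneous for the weight, then
\begin{equation}\label{eq:linear}
\mean{[y]F}_r=(\wt(F)+g-1-3r)\,\mean{F}_r .
\end{equation}
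\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:parts} to $F\exp S$. Since $D_hS=-[hx^2]/2$ and $x+x^2/2=(y^2-1)/2$, this gives \eqref{eq:square}.

Let $\partial$ and $\partial_{\wt}$ be the derivations that multiply a homogeneous element by its degree and by its weight. Evaluating on brackets shows that $3\partial=\partial_{\wt}+\frac12D_y-\frac32D_1$. The mean commutes with $\partial$, and $\partial S=S/2$. Hence
\[
3\partial\mean{F}=\mean{\partial_{\wt}F+\tfrac12D_yF-\tfrac32D_1F-\tfrac14[x^3]F}.
\]
Now $x^3=(y-3)(y^2-1)+4y-4$, so \eqref{eq:square} with $h=y-3$ gives
\[
\mean{[x^3]F}=\mean{2\chi F+2D_yF-6D_1F+4[y]F}.
\]
Therefore $3\partial\mean{F}=\mean{\partial_{\wt}F-\frac{\chi}{2}F-[y]F}$, which is \eqref{eq:linear}.
\end{proof}

\section{Computation of the relations}\label{s3}

We first express the Faber--Zagier relations as means (\S\ref{ss:FZ}). We then compare them with the Pfaffian relations (\S\ref{ss:comparison}) and return to Morita's conjecture (\S\ref{ss:conjecture}).

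Throughout, we fix a degree $r$. The \emph{excess} of an element $F\in\cT$ that is homogeneous for the weight is
\[
\epsilon(F)=3r-g-1-\wt(F).
\]
We call $F$ \emph{admissible} if its excess is even and non-negative. A \emph{monomial of length $\ell$} is a product of $\ell$ brackets of the form $[e^iy^j]$.

\subsection{The Faber--Zagier relations as means}\label{ss:FZ}

For $k=3i+j\geq1$ with $j\in\{0,1\}$, put $\mu_k=e^iy^j$, so that $[e\mu_k]$ has weight $k$. Evaluate the series $f_0$ and $f_1$ of the introduction at $t=e/288$. Let $F_\sigma\in\cT$ be the coefficient of $\prod_ip_{\sigma_i}$ in
\[
\exp\big[e\log(f_0-f_1y)\big].
\]
Since $f_0-f_1y=1+\sum_kc_kp_k\mu_k$ with all $c_k\neq0$, the element $F_\sigma$ has weight $|\sigma|$. It is a non-zero multiple of $\prod_i[e\mu_{\sigma_i}]$ plus a combination of shorter monomials of the same weight. Condition $(*)$ says exactly that $F_\sigma$ is admissible.

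\begin{lem}\label{lem:FZ}
We have $\mean{F_\sigma}_r=(-288)^{-r}\,\FZ(r,\sigma)$.
\end{lem}

\begin{proof}
Let $E_1$ be the $\bQ[e^{\pm1}]$-linear Gaussian mean in the single variable $x$, given by $E_1(x^{2k})=(2k-1)!!\,e^k$ and $E_1(x^{2k+1})=0$. Put $Y=-x^3/6+e\log(f_0-f_1y)$.

By the exponential formula, $\log\bE(\exp[Y])$ and $\log E_1(\exp(Y/e))$ are sums over the same connected graphs, with vertices decorated by monomials of $Y$ and with the same coefficients. A graph with first Betti number $b$ and $i$ letters $e$ contributes $[e^{i+b}]$ to the first sum and $e^{i+b-1}$ to the second. Hence
\begin{equation}\label{eq:connected}
\bE(\exp[Y])=\exp[e\log Z],\qquad Z=E_1\big((f_0-f_1y)\exp(-x^3/6e)\big).
\end{equation}
Termwise computation gives
\[
E_1(\exp(-x^3/6e))=\sum_{i\geq0}\frac{(6i-1)!!}{6^{2i}(2i)!}\,e^i=A(e/288).
\]
Inserting a factor $x$ multiplies the $i$th term of this sum by $-12i/(6i-1)$. Inserting $y=1+x$ thus multiplies it by $-(6i+1)/(6i-1)$, and gives $-B(e/288)$. So $Z=\Psi(e/288)$. Since $[e^{k+1}]=-(-1)^k\kappa_k$ for all $k\geq0$, we obtain
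\[
[e\log Z]=-\sum_k\psi_k\kappa_k(-288)^{-k}.
\]
It remains to compare coefficients in \eqref{eq:connected}.
\end{proof}

\begin{prop}\label{prop:span}
The part of degree $r$ of $\FZ_g$ is spanned by the elements $\mean{F}_r$ with $F$ admissible.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:FZ}, it suffices to prove that $\mean{F}_r\in\FZ_g$ for every admissible monomial $F$. We use induction on the length and, for a fixed length, on the number of letters $y$. A factor $[1]$ makes $F$ zero, and a factor $[e]=\chi$ can be removed. Three cases remain.

Suppose that $F=[y]F'$. By \eqref{eq:linear}, we have $\mean{F}_r=-\epsilon(F)\mean{F'}_r$. If $\epsilon(F)=0$, this vanishes. Otherwise $\epsilon(F')=\epsilon(F)-2$ is even and non-negative, and $F'$ is shorter than $F$.

Suppose that $F=[hy^2]F'$ with $h=e^iy^j$, and apply \eqref{eq:square}. The term $[h]F'$ has excess $\epsilon(F)+2$, and the term $[eh']F'$ has excess $\epsilon(F)$. Both have the same length as $F$ and fewer letters $y$. The term $D_hF'$ is a combination of shorter monomials of excess $\epsilon(F)$.

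In the last case, every factor of $F$ has the form $[e\mu_k]$. Then $F$ is a multiple of an admissible $F_\sigma$ plus a combination of shorter admissible monomials, and Lemma~\ref{lem:FZ} applies.
\end{proof}

\subsection{Comparison with the Pfaffian relations}\label{ss:comparison}

Substituting $x=\xi+u+vw$ in $S$ and using \eqref{eq:zero}, we find
\begin{equation}\label{eq:S}
S=S'-\tfrac12u[\xi^2]-\tfrac12u^2v,\qquad
S'=-\tfrac16\big([\xi^3]+3v[w\xi^2]+3v^2[w^2\xi]+v^3[w^3]\big).
\end{equation}
Each of the four terms of $S'$ has weight $0$.

Let $F$ be homogeneous for the weight. Substituting $y=\xi+z+vw$ in $F$ gives an expansion
\begin{equation}\label{eq:expansion}
F\exp S'=\sum G\,z^av^b\qquad(a,b\geq0).
\end{equation}
Here each $G\in\cT_0$ is homogeneous for the degree and for the number of legs, and each term has weight $\wt(F)$. Only finitely many terms have $G$ of a given degree, because the four brackets in $S'$ have positive degrees.

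\begin{prop}\label{prop:formula}
Put $\epsilon=\epsilon(F)$. Then
\begin{equation}\label{eq:formula}
\mean{F}_r=\sum\bE(G)\prod_{i=0}^{b-1}(2i-\epsilon),
\end{equation}
where the sum runs over the terms of \eqref{eq:expansion} for which $G$ has degree $r$ and an even number $2m$ of legs. Each such term satisfies
\begin{equation}\label{eq:balance}
a+g-m=2b-1-\epsilon .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:weight}, such a term has weight $3r-m+a-2b$. This equals $\wt(F)=3r-g-1-\epsilon$, which is \eqref{eq:balance}.

By \eqref{eq:S}, a term of \eqref{eq:expansion} contributes
\[
\bE\big(G\,z^av^b\exp(-u[\xi^2]/2)\exp(-u^2v/2)\big)
\]
to $\mean{F}$. By Lemma~\ref{lem:split}(2), this is zero if $G$ has an odd number of legs. Suppose that $G$ has $2m$ legs. Lemma~\ref{lem:split}(3) gives
\[
\bE([\xi^2]^kG)=2^k(m-g)(m-g+1)\cdots(m-g+k-1)\,\bE(G).
\]
By Lemma~\ref{lem:split}(2) and the binomial series, we may therefore replace $G\exp(-u[\xi^2]/2)$ by $\bE(G)\,(1+u)^{g-m}$. The contribution is thus
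\[
\bE(G)\cdot\bE\big(z^{a+g-m}v^b\exp(-u^2v/2)\big).
\]

For any power series $\phi=\sum_k\phi_ku^k$ with rational coefficients, Lemma~\ref{lem:split}(2) gives
\[
\bE\big(\phi\,v^b\exp(-u^2v/2)\big)=\sum_{k=0}^b\frac{(b+k)!}{k!}\Big(-\frac12\Big)^k\phi_{b-k}
=b!\,\operatorname*{Res}_{u=0}\frac{\phi\,du}{(u+u^2/2)^{b+1}} .
\]
In particular, the contribution is a rational multiple of $\bE(G)$, so only the terms with $G$ of degree $r$ matter.

For these terms, take $\phi=z^{a+g-m}=z^{2b-1-\epsilon}$. Change the variable to $\zeta=u+u^2/2$, so that $z^2=1+2\zeta$ and $d\zeta=z\,du$. The last expression becomes $b!$ times the coefficient of $\zeta^b$ in $(1+2\zeta)^{b-1-\epsilon/2}$. This is $\prod_{i=0}^{b-1}(2i-\epsilon)$.
\end{proof}

\begin{thm}\label{thm:comparison}
For every $g\geq2$, we have $I_g=\FZ_g$.
\end{thm}

\begin{proof}
Let $F$ be admissible, and consider a term of \eqref{eq:formula}. If $m>g$, then $\bE(G)\in I_g$ by Lemma~\ref{lem:split}(1). If $m\leq g$, then \eqref{eq:balance} gives $\epsilon\leq2b-1$. As $\epsilon$ is even and non-negative, it is one of the numbers $0,2,\dots,2b-2$, so the product in \eqref{eq:formula} vanishes. Hence $\mean{F}_r\in I_g$, and $\FZ_g\subset I_g$ by Lemma~\ref{lem:FZ}.

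Conversely, the part of degree $r$ of $I_g$ is spanned by the means $\bE(G)$, where $G\in\cT_0$ has degree $r$ and $2g+2$ legs. By \eqref{eq:weight}, such a $G$ has excess $0$. Since $S$ has positive degree, we have $\bE(G)=\mean{G}_r$. This lies in $\FZ_g$ by Proposition~\ref{prop:span}.
\end{proof}

Theorem~\ref{A} follows from Theorems~\ref{thm:invariants} and~\ref{thm:comparison}.

\begin{eg}
Take $g=3r-1$ and $F=1$. Then $\epsilon=0$, and only the term with $b=0$ survives in \eqref{eq:formula}. So $\FZ(r,\emptyset)$ is a non-zero multiple of $\bE([\xi^3]^{2r})$, which is the sum over all trivalent graphs with $2r$ vertices. For $g=5$, this is the relation $5e_1^2+72e_2=0$.
\end{eg}

\begin{thm}\label{thm:universal}
An element of $P$ vanishes for every Frobenius deformation if and only if it lies in $\FZ_g$. In particular, the Faber--Zagier relations hold in $H^*(\Gamma_g;\bQ)$.
\end{thm}

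\begin{proof}
The ideal $I_g=\FZ_g$ vanishes for every deformation by Lemma~\ref{lem:vanishing}. By Theorem~\ref{thm:invariants}, nothing else vanishes for the universal one. The last statement is the case of Example~\ref{eg:bundle}.
\end{proof}

\begin{rmk}[\emph{Interpretation in terms of the theta class}]
On the fibre powers of the universal surface bundle, the projection $\pi$ is represented by classes $\pi_{ij}$ of degree $1$. The class $\sum_{i,j}n_in_j\pi_{ij}$ is a multiple of the pull-back of the theta class along the Abel--Jacobi map with multiplicities $n_i$. Up to a non-zero scalar, $\cK$ is the coefficient of $n_1\cdots n_{2g+2}$ in its $(g+1)$st power. Theorem~\ref{thm:comparison} thus says that this one relation, multiplied by tautological classes and integrated along the fibres, yields precisely the Faber--Zagier relations.
\end{rmk}

\subsection{Consequences for Morita's conjecture}\label{ss:conjecture}

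\begin{thm}\label{thm:conjecture}
\begin{enumerate}
\item Put $r=\lfloor g/2\rfloor$. The difference $\dim\fA_g^{\,r}-\dim\fA_g^{\,g-2-r}$ tends to infinity with $g$. In particular, \textup{(M2)} fails for all sufficiently large $g$.
\item Assertion \textup{(M1)} holds if and only if $\FZ_g$ is the kernel of $P\to\mathcal{R}_g$.
\item Given Faber's calculations recalled in the introduction, \textup{(M1)} and \textup{(M2)} hold for $g\leq23$, and \textup{(M2)} fails for $g=24$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $p(n)$ be the number of partitions of $n$. Let $\nu(n)$ be the number of those whose parts are either equal to $2$ or not congruent to $2$ modulo $3$. Completing $\sigma$ by parts equal to $2$ shows that exactly $\nu(3r-g-1)$ partitions satisfy $(*)$. Both $p$ and $\nu$ are non-decreasing, and both $3r-g-1$ and $g-2-r$ are at most $r-1$. Theorem~\ref{A} therefore gives
\[
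\dim\fA_g^{\,r}-\dim\fA_g^{\,g-2-r}\;\geq\;p(r)-p(r-1)-\nu(r-1).
\]

The difference $p(n)-p(n-1)$ counts the partitions of $n$ with no part equal to $1$, and it is non-decreasing for $n\geq1$. Hence $p(r)-p(r-1)\geq(p(r)-1)/r$. By the Hardy--Ramanujan formula, this is $\exp(\pi\sqrt{2r/3}-O(\log r))$.

On the other hand, for $0<s<1$, comparison with an integral gives
\[
\sum_{j\geq1}-\log\big(1-\exp(-3js)\big)\leq\frac{\pi^2}{18s}.
\]
The parts $3j+1$ with $j\geq1$ satisfy the same bound, and the parts $1$ and $2$ contribute $O(\log(2/s))$. Evaluating the generating function of $\nu$ at $\exp(-s)$, we obtain
\[
\log\nu(n)\leq ns+\frac{\pi^2}{9s}+O(\log(2/s)).
\]
The choice $s=\pi/(3\sqrt n)$ gives $\log\nu(n)\leq\frac{2\pi}{3}\sqrt n+O(\log n)$. Since $2/3<\sqrt{2/3}$, this proves (1).

The graded algebras $\fA_g$ and $P/\FZ_g$ both surject onto $\mathcal{R}_g$, by \cite{KM96,KM01} and Theorem~\ref{thm:universal} respectively. By Theorem~\ref{A}, they have the same finite dimension in each degree. So one of these surjections is injective if and only if the other is. This proves (2).

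The statements on (M2) in (3) follow from Theorem~\ref{A} and Faber's calculations. For $g\leq23$, the map $P/\FZ_g\to\mathcal{R}_g$ is non-zero on the socle, because $e_{g-2}\neq0$ in $\mathcal{R}_g$ by \cite{Fab}. It is therefore injective, and (M1) follows from (2).
\end{proof}

\end{document}
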